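\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{claim}[definition]{Claim}

\title{On commuting homeomorphisms of a ball without common periodic points}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dress}{\mathcal{D}r}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\renewcommand{\epsilon}{\varepsilon}
\ren 
```

Correction: the preamble above was cut off; the complete paper follows.

```latex
\documentclass[a4paper,10pt]{amsart}
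\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{claim}[definition]{Claim}

\title{On commuting homeomorphisms of a ball without common periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dress}{\mathcal{D}r}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aff}{Aff}

\begin{document}

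\begin{abstract}
 We construct two commuting bi-Lipschitz homeomorphisms of a closed ball which have no common periodic point,
 and an abelian group of smooth diffeomorphisms of a closed ball which has no finite orbit.
 It follows that a finitely generated linear group in characteristic zero has a finite orbit
 in all of its actions on closed balls if and only if it is virtually cyclic.
\end{abstract}

\maketitle

\section{Introduction}

By Brouwer's theorem, every homeomorphism of a closed ball has a fixed point.
More generally, every homeomorphism of a compact manifold of non-zero Euler characteristic has a periodic point \cite{Ful53}.
The \emph{common periodic point problem} asks whether this remains true for commuting homeomorphisms:
Does every action of $\ZZ^2$, or of any abelian group, on such a manifold have a finite orbit?

There is a long line of positive results on surfaces.
Lima proved that continuous actions of $\RR^k$ on compact surfaces of non-zero Euler characteristic have fixed points \cite{Lim64}.
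Bonatti \cite{Bon89} and Handel \cite{Han92} found common fixed points for commuting diffeomorphisms of $S^2$ near the identity,
and Franks, Handel and Parwani showed that every abelian group of orientation-preserving $C^1$-diffeomorphisms of $S^2$
has an orbit with at most two elements \cite{FHP07}.

In high dimensions, common \emph{fixed} points need not exist, because $(\ZZ/30)^2$ acts on a ball without fixed points
by a theorem of Oliver \cite{Oli75}. Of course, every point is periodic in this example.
Larger finite groups do not help either: Mundet i Riera has shown that a finite group acting smoothly on $D^n$
has an orbit whose size is bounded in terms of $n$ \cite{Mun20}.
An infinite product of Oliver's actions has no finite orbit, but it lives on the Hilbert cube.
We are not aware of an earlier answer to the problem for balls of any finite dimension $n \geq 3$.

This article answers it in the negative. We prove that \emph{for all sufficiently large $n$, both $D^n$ and $S^n$ admit
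two commuting bi-Lipschitz homeomorphisms, arbitrarily $C^0$-close to the identity, which have no common periodic point}
(Theorem \ref{thm_main}). For even $n$, the action on $D^n$ is smooth away from a totally disconnected compact subset of the boundary.
If we allow infinitely many generators, the singularities disappear:
\emph{There is a countable abelian group of $C^\infty$-diffeomorphisms of $D^n$ without finite orbits} (Theorem \ref{thm_smooth}).

The group $\ZZ^2$ turns out to be the only missing case in a classification.
\emph{A finitely generated subgroup of $GL_d(\CC)$ has a finite orbit in every action on a closed ball
if and only if it is virtually cyclic} (Theorem \ref{thm_linear}).
This applies in particular to virtually poly-$\ZZ$-groups.

The method goes back to Winges' work on the Farrell--Jones Conjecture \cite[\S 2]{Win15}.
He shrinks the stabilisers of an action by repeatedly replacing points with Oliver's contractible complexes,
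and he bounds the dimension of the outcome in terms of the depth of the acting finite group.
This provides contractible $\ZZ^2$-complexes of bounded dimension with arbitrarily large, but finite, orbits.
We have to repeat the replacement infinitely often, so no single step may raise the dimension.
Two devices achieve this. A commuting flow sweeps all finite orbits into submanifolds of dimension four.
Around these, the action is a rotation, and rotations of $\ZZ^2$ can be deformed into each other without creating finite orbits.
Hence the same normal directions are available again in the next step.
The limit is taken over nested families of tubes, much as in the construction of Bowen and Franks for a single map \cite{BF76}.

Our results have limits which should be stated.
We do not decide whether two commuting $C^1$-diffeomorphisms of a ball have a common periodic point,
and we do not settle the analogue of Lima's theorem for commuting flows in higher dimensions.
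No attempt is made to estimate $n$.

In \S \ref{sec_resolutions}, we define the data needed for one replacement step.
Assuming their existence, we prove the results on $\ZZ^2$ in \S \ref{sec_iteration}.
The data are constructed from Oliver's theorem in \S \ref{sec_existence}.
Smooth actions and linear groups are treated in \S \ref{sec_smooth} and \S \ref{sec_linear}.
The appendix contains the version of the equivariant Poincar\'e--Hopf theorem which is used in \S \ref{sec_existence}.

\section{Resolving finite orbits in tubes}\label{sec_resolutions}

Throughout, $\Gamma := \ZZ^2$, $m \geq 1$ and $n := 4 + 2m$, unless another value of $n$ is specified.
Smooth means $C^\infty$, and manifolds may have a boundary. Let $\HH^k := [0,\infty) \times \RR^{k-1}$.
An \emph{embedding} of a subset of $\HH^n$ into an $n$-manifold is a map which extends to a diffeomorphism
from an open neighbourhood in $\HH^n$ onto an open subset. In particular, it maps boundary points to boundary points.

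Put $f_+(x) := \abs{x}^2 - 1$ for $x \in \RR^4$. Choose a smooth function $f_-$ on $\RR^4$ with regular value $0$
such that $\{ f_- \leq 0 \}$ is a compact regular neighbourhood of a wedge of two circles. For a sign $\epsilon \in \{+,-\}$, define
\begin{equation*}
 Y_\epsilon := \{ (t,x) \in [0,\infty) \times \RR^4 \mid t^2 + f_\epsilon(x) = 0 \}.
\end{equation*}
This is a compact, connected $4$-manifold with non-empty boundary, and $\chi(Y_\pm) = \pm 1$.
It is a two-sided hypersurface in $\HH^5$ which meets the boundary transversely,
so it has a tubular neighbourhood $Y_\epsilon \times \CC$ in $\HH^6$.
Fixing one, we regard
\begin{equation*}
 E_\epsilon := Y_\epsilon \times \CC^m
\end{equation*}
as an open subset of $\HH^6 \times \CC^{m-1} = \HH^n$. Points of $E_\epsilon$ are written as $(y,z)$.
We call $Y_\epsilon = Y_\epsilon \times \{0\}$ the \emph{core}, and we set
\begin{equation*}
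 T_\epsilon(r) := \{ (y,z) \in E_\epsilon \mid \abs{z} \leq r \}, \qquad T_\epsilon := T_\epsilon(1).
\end{equation*}
Let $B \subset \HH^n$ be a closed half-ball about the origin which is a neighbourhood of both $T_+(2)$ and $T_-(2)$.

\begin{definition}\label{def_rotation}
 Let $L$ be an abelian group. A \emph{rotation action} of $L$ on $E_\epsilon$ is an action of the form
 \begin{equation*}
  v \cdot (y,z_1,\dots,z_m) = (y, \omega_1(v)z_1, \dots, \omega_m(v)z_m)
 \end{equation*}
 for characters $\omega_1,\dots,\omega_m \colon L \to S^1$. It is \emph{irrational} if each of these characters has infinite image.

 Fix a character $\omega_0$ of $\Gamma$ with infinite image.
 The \emph{standard action} $\rho$ is the rotation action of $\Gamma$ with $\omega_1 = \dots = \omega_m = \omega_0$.
\end{definition}

The following observation depends on the rank being at least two.

\begin{lemma}\label{lem_twist}
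 Let $\lambda_0$ and $\lambda_1$ be irrational rotation actions of a group $L \cong \ZZ^2$ on $E_\epsilon$, and let $0 < r_0 < r_1$.
 There is a smooth action of $L$ on $E_\epsilon$ which preserves $\abs{z}$, agrees with $\lambda_0$ for $\abs{z} \leq r_0$
 and with $\lambda_1$ for $\abs{z} \geq r_1$, and has no finite orbits outside the core.
\end{lemma}
\begin{proof}
 The characters of $L$ form a $2$-torus, and only countably many of them have finite image.
 Two distinct points of the torus are joined by uncountably many smooth arcs with pairwise disjoint interiors.
 Hence they are joined by one whose interior contains only characters with infinite image.
 We can therefore choose smooth paths $\omega_1^r,\dots,\omega_m^r$, $r \in [0,\infty)$, of characters with infinite image
 which define $\lambda_0$ for $r \leq r_0$ and $\lambda_1$ for $r \geq r_1$. Put
 \begin{equation*}
  v \cdot (y,z) := \big(y, \omega_1^{\abs{z}}(v)z_1, \dots, \omega_m^{\abs{z}}(v)z_m \big).
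 \end{equation*}
 This is an action since $\abs{z}$ is preserved. If $z \neq 0$, a non-zero coordinate of $z$ takes infinitely many values along the orbit.
\end{proof}

Let $e_1, e_2$ be the standard basis of $\Gamma$, and set $S := \{ 0, \pm e_1, \pm e_2, \pm(e_2 - e_1) \}$.
A \emph{similarity} of $\HH^n$ is a Euclidean similarity which maps $\HH^n$ onto itself.

\begin{definition}\label{def_resolution}
 A \emph{resolution of $T_\epsilon$} consists of a smooth action $\beta_\epsilon$ of $\Gamma$ on $E_\epsilon$,
 a finite $\Gamma$-set $I_\epsilon$ without fixed points, a $\Gamma$-invariant choice of signs $\epsilon(j)$ for $j \in I_\epsilon$,
 a map $c \colon \Gamma \times I_\epsilon \to \Gamma$, and similarities $s_j$, $j \in I_\epsilon$, of $\HH^n$
 which have a common ratio at most $\frac12$. We require the following:
 \begin{enumerate}
  \item\label{r_support} The action $\beta_\epsilon$ agrees with $\rho$ for $\abs{z} \geq \frac14$.
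   The sets $s_j(T_{\epsilon(j)})$ are pairwise disjoint subsets of $\{ \abs{z} < \frac14 \} \subset E_\epsilon$.
  \item\label{r_model} For all $v \in \Gamma$ and $j \in I_\epsilon$, we have
   $\beta_\epsilon(v) \circ s_j = s_{vj} \circ \rho(c(v,j))$ on $T_{\epsilon(j)}$.
  \item\label{r_cocycle} We have $c(v+w,j) = c(v,wj) + c(w,j)$ and $c(S \times I_\epsilon) \subset S$.
   The map $c(-,j)$ restricts to an isomorphism from the stabiliser $\Gamma_j$ onto $\Gamma$.
  \item\label{r_orbits} Every finite orbit of $\beta_\epsilon$ lies in $\bigcup_j s_j(T_{\epsilon(j)})$.
 \end{enumerate}
\end{definition}

So a resolution replaces the fixed core of a tube by finitely many smaller tubes.
None of these is invariant, and the stabiliser of each acts on it by a copy of the standard action.

\begin{theorem}\label{thm_existence}
 For all sufficiently large $m$, both $T_+$ and $T_-$ admit a resolution.
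\end{theorem}

The proof is postponed to \S \ref{sec_existence}.

\section{Iterated resolutions}\label{sec_iteration}

Fix resolutions of $T_+$ and $T_-$. We declare $T_\epsilon$ to be the only \emph{tube of level $0$} in $E_\epsilon$.
The \emph{tubes of level $k+1$} in $E_\epsilon$ are the sets $s_j(T)$, where $j \in I_\epsilon$ and $T$ is a tube of level $k$ in $E_{\epsilon(j)}$.
The tubes of level $k$ are pairwise disjoint, meet $\partial \HH^n$ and have Euclidean diameter at most $2^{-k}\operatorname{diam}(B)$.
For $k \geq 1$, each of them lies in a tube of level $k-1$.

Set $\alpha_\epsilon^0 := \rho$, and define recursively
\begin{equation*}
 \alpha_\epsilon^{k+1}(v) :=
 \begin{cases}
  s_{vj} \circ \alpha^k_{\epsilon(j)}(c(v,j)) \circ s_j^{-1} & \text{on } s_j(T_{\epsilon(j)}), \ j \in I_\epsilon, \\
  \beta_\epsilon(v) & \text{elsewhere.}
 \end{cases}
\end{equation*}

\begin{proposition}\label{prop_iteration}
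 There is a constant $K$ such that the following holds for all $k$ and $\epsilon$:
 \begin{enumerate}
  \item\label{i_smooth} $\alpha_\epsilon^k$ is a smooth action of $\Gamma$ on $E_\epsilon$ which agrees with $\rho$ for $\abs{z} \geq \frac14$.
  \item\label{i_permute} It permutes the tubes of level $k$, and every orbit of tubes has at least $2^k$ elements.
   For $l \geq k$, the action $\alpha^l_\epsilon$ induces the same permutations and agrees with $\alpha^k_\epsilon$ outside these tubes.
  \item\label{i_orbits} Every finite orbit of $\alpha_\epsilon^k$ lies in the union of the tubes of level $k$.
  \item\label{i_derivative} For $v \in S$, the derivative of $\alpha^k_\epsilon(v)$ has Euclidean norm at most $K$ on $T_\epsilon$.
 \end{enumerate}
\end{proposition}
\begin{proof}
 Let $K$ bound the derivatives of the finitely many maps $\rho(v)$ and $\beta_\epsilon(v)$, $v \in S$, on the compact sets $T_\epsilon$.
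 We use induction on $k$, for both signs at once. References of the form \ref{def_resolution}(\ref{r_model}) are to the conditions on a resolution.

 Assertion (\ref{i_smooth}) is clear for $k = 0$. If it holds for $k$, then \ref{def_resolution}(\ref{r_model}) shows that the two formulas
 for $\alpha^{k+1}_\epsilon(v)$ agree on the part of $s_j(T_{\epsilon(j)})$ which corresponds to $\abs{z} \geq \frac14$.
 So $\alpha^{k+1}_\epsilon(v)$ is smooth. The cocycle identity for $c$ makes $\alpha^{k+1}_\epsilon$ an action.
 This proves (\ref{i_smooth}) for all $k$, and with it the case $k = 0$ of (\ref{i_permute}).
 The other assertions are clear for $k = 0$.

 The stabiliser $\Gamma_j$ acts on $s_j(T_{\epsilon(j)})$ through $\alpha^k_{\epsilon(j)}$ and an isomorphism $\Gamma_j \cong \Gamma$.
 Hence the $\Gamma_j$-orbit of a tube of level $k+1$ in $s_j(T_{\epsilon(j)})$ has at least $2^k$ elements.
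 Since $j$ is not fixed by $\Gamma$, its $\Gamma$-orbit has at least $2^{k+1}$ elements.
 The rest of (\ref{i_permute}) is immediate from the recursion.

 The complement of the tubes of level $1$ is invariant, and contains no finite orbit by \ref{def_resolution}(\ref{r_orbits}).
 If $s_j(x)$ has a finite orbit under $\alpha_\epsilon^{k+1}$, then $x$ has a finite orbit under $\alpha^k_{\epsilon(j)}$.
 This gives (\ref{i_orbits}).
 Finally, $s_j$ and $s_{vj}$ have the same ratio, and $c(v,j) \in S$ for $v \in S$. This gives (\ref{i_derivative}).
\end{proof}

\begin{theorem}\label{thm_main}
 For all sufficiently large $n$, the group $\ZZ^2$ acts on $D^n$ and on $S^n$ by bi-Lipschitz homeomorphisms without finite orbits.
 The two generators can be chosen arbitrarily $C^0$-close to the identity.
 If $n$ is even, the action on $D^n$ can be chosen to be smooth outside a compact, totally disconnected, invariant subset of $\partial D^n$.
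\end{theorem}
\begin{proof}
 Suppose first that $n = 4 + 2m$, with $m$ as in Theorem \ref{thm_existence}. We use the hemisphere
 \begin{equation*}
  D := \{ (y,z) \in \HH^5 \times \CC^m \mid \abs{y}^2 + \abs{z}^2 = 1 \}
 \end{equation*}
 as a model for $D^n$. Since $Y_+$ is the unit hemisphere in $\HH^5$, the map $(y,z) \mapsto (1 + \abs{z}^2)^{-1/2}(y,z)$
 identifies $E_+$ with an open subset of $D$. The standard action extends to an isometric action on $D$,
 which has no finite orbits outside the core. So each $\alpha^k_+$ extends to a smooth action $\alpha^k$ on $D$.

 The Euclidean metric and the metric of $D$ are comparable on the compact set $T_+$.
 By Proposition \ref{prop_iteration}(\ref{i_derivative}), the maps $\alpha^k(v)$, $v \in S$, are uniformly Lipschitz.
 By Proposition \ref{prop_iteration}(\ref{i_permute}), the sequence $(\alpha^k(v))_k$ converges uniformly for every $v \in \Gamma$.
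 The limit is an action $\alpha$ of $\Gamma$ by bi-Lipschitz homeomorphisms.
 It permutes the tubes of level $k$ in the same way as $\alpha^k$, and agrees with $\alpha^k$ outside them.

 Let $C$ be the set of points which lie in a tube of level $k$ for every $k$.
 This is a compact, totally disconnected, invariant subset of $\partial D$, and $\alpha$ is smooth on its complement.
 The orbit of a point of $C$ meets at least $2^k$ disjoint tubes for every $k$, so it is infinite.
 Any other point lies outside the tubes of level $k$ for some $k$.
 Its orbit is then an orbit of $\alpha^k$, and is infinite by Proposition \ref{prop_iteration}(\ref{i_orbits}).

 Let $\delta > 0$. Since $T_+(2)$ misses a point of $\partial D$, there is a diffeomorphism $g$ of $D$
 such that $g(T_+(2))$ has diameter less than $\delta$. Choose an irrational rotation action $\lambda$ on $D$ so close to the trivial action
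 that $g\lambda(e_1)g^{-1}$ and $g\lambda(e_2)g^{-1}$ are $\delta$-close to the identity.
 By Lemma \ref{lem_twist}, we can change $\alpha$ outside $T_+$, without creating finite orbits,
 so that it preserves $T_+(2)$ and agrees with $\lambda$ on the complement.
 After conjugating by $g$, both generators are $\delta$-close to the identity.

 For odd $n$, take the product of the action on $D^{n-1}$ with the trivial action on an interval.
 For spheres, double the action on $D^n$.
\end{proof}

\begin{remark}
 The actions $\alpha^k$ are smooth, and all their orbits have at least $2^k$ elements.
 So the bound of \cite{Mun20} for finite groups does not extend to smooth actions of $\ZZ^2$.
\end{remark}

\section{Existence of resolutions}\label{sec_existence}

As in \cite[\S 2]{Win15}, let $\dress$ be the class of finite groups $G$ which have a series $P \unlhd H \unlhd G$
such that $H/P$ is cyclic, and $P$ and $G/H$ have prime power order.
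A group in $\dress$ has non-cyclic Sylow subgroups for at most two primes. Therefore,
\begin{equation*}
 F := (\ZZ/105)^2
\end{equation*}
does not lie in $\dress$. We use the following special case of Oliver's description of the fixed point sets of actions on balls.

\begin{theorem}[Oliver {\cite{Oli75}, \cite[Thm.~0.1]{Oli96}}]\label{thm_oliver}
 Let $G \notin \dress$ be a finite group, and let $N$ be a closed, connected, stably parallelisable manifold.
 Then $G$ acts smoothly on some closed ball with fixed point set diffeomorphic to $N$.
\end{theorem}

Since $F$ is abelian of odd order, every real representation of a subgroup of $F$ is a sum of a trivial representation
and of non-trivial complex characters. In particular, if $H \leq H' \leq F$ and $F$ acts smoothly on $W$,
then each component of $W^{H'}$ has even codimension in the component of $W^H$ which contains it.

\begin{lemma}\label{lem_finiteaction}
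 For all sufficiently large $m$ and both signs $\epsilon$, there is a smooth action of $F$ on $E_\epsilon$ with the following properties:
 \begin{enumerate}
  \item It agrees with a rotation action outside a compact set.
  \item The fixed point set $E_\epsilon^F$ is a compact, connected $4$-manifold with Euler characteristic $0$.
  \item For every proper subgroup $H < F$, each component of $E_\epsilon^H$ has dimension at least $6$ and meets $\partial E_\epsilon$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Let $N_+$ be the $2$-torus and $N_-$ the $2$-sphere, so that $\chi(Y_\epsilon) + \chi(N_\epsilon) = 1$.
 By Theorem \ref{thm_oliver}, $F$ acts smoothly on a ball $D_0$ with fixed point set $N_\epsilon$.
 The dimension of $D_0$ is even, and $N_\epsilon$ lies in its interior.
 Let $U_1$ be a sum of non-trivial complex characters of $F$ in which each non-trivial character occurs.
 If $H$ is a proper subgroup, then $\abs{F/H} \geq 3$, so $\dim_\RR U_1^H \geq 4$.

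 Choose an invariant smooth function $q$ on $D_0$ which is positive in the interior and vanishes to first order on the boundary. Put
 \begin{equation*}
  D_1 := \{ (x,w) \in D_0 \times (\RR^2 \oplus U_1) \mid \abs{w}^2 \leq q(x) \},
 \end{equation*}
 where $F$ acts trivially on $\RR^2$. Rescaling $w$ shows that the diffeomorphism type of $D_1$ does not depend on $q$,
 so $D_1$ is a smooth ball. If $m$ is large, we can choose $U_1$ such that $\dim D_1 = 4 + 2m$.
 We have $D_1^F \cong N_\epsilon \times D^2$.
 For $H < F$, each component of $D_1^H$ has dimension at least $6$ and meets the boundary.

 A fixed point in $\partial D_1$ has a neighbourhood of the form $\HH^4 \times U$, where $U \cong \CC^m$ is a sum of non-trivial characters.
 These characters define a rotation action of $F$ on $E_\epsilon$, for which the points of $\partial Y_\epsilon$ have neighbourhoods of the same form.
 Let $W$ be the equivariant boundary connected sum of $E_\epsilon$ and $D_1$ at two such points.
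 As $D_1$ is a ball, the disc theorem gives a non-equivariant diffeomorphism $W \cong E_\epsilon$ which is the identity outside a compact set.
 Transporting the action along it, we obtain the first property.

 The fixed point set is the boundary connected sum of $Y_\epsilon$ and $N_\epsilon \times D^2$.
 Its Euler characteristic is $\chi(Y_\epsilon) + \chi(N_\epsilon) - 1 = 0$.
 The third property is inherited from $D_1$, since $Y_\epsilon \times U^H$ is connected
 and is glued to a component of $D_1^H$ of the same dimension.
\end{proof}

The fixed point set is not empty, but its Euler characteristic vanishes, so a flow can move all of its points.
Let $J$ be the vector field $(y,z) \mapsto (0,iz)$ on $E_+$ and $E_-$. It commutes with all rotation actions.

\begin{proposition}\label{prop_field}
 Let $F$ act on $W := E_\epsilon$ as in Lemma \ref{lem_finiteaction}.
 There is a smooth, invariant vector field $\xi$ on $W$ which is tangent to $\partial W$ and agrees with $J$ outside a compact set,
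 together with finitely many embeddings $\iota_a \colon B \to W$, signs $\epsilon(a)$ and proper subgroups $H_a < F$ such that:
 \begin{enumerate}
  \item\label{f_equivariant} $\iota_a$ is equivariant for a diagonal unitary action of $H_a$ on the last factor of $\HH^n = \HH^6 \times \CC^{m-1}$.
  \item\label{f_disjoint} The sets $g\iota_a(B)$, for all $a$ and all $gH_a \in F/H_a$, are pairwise disjoint.
  \item\label{f_model} $\iota_a^*\xi = J$ in a neighbourhood of $Y_{\epsilon(a)}$.
  \item\label{f_zeros} The zero set of $\xi$ is the union of the sets $g\iota_a(Y_{\epsilon(a)})$.
 \end{enumerate}
\end{proposition}

This is proved in the appendix. The last ingredient ensures that the set $S$ reproduces itself,
like the nucleus of a contracting self-similar group \cite{Nek05}.

\begin{lemma}\label{lem_hexagon}
 Let $L \leq \Gamma$ have finite index. There are an isomorphism $\theta \colon L \to \Gamma$ and a set $R$ of coset representatives
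 such that $\theta(v + u - u') \in S$ whenever $v \in S$, $u, u' \in R$ and $v + u - u' \in L$.
\end{lemma}
\begin{proof}
 The group $L$ has a basis $b_1 = (p,0)$, $b_2 = (q,d)$ with $0 \leq q < p$ and $d > 0$.
 Set $\theta(b_1) := e_1$, $\theta(b_2) := e_2$ and $R := \{ (x,y) \in \Gamma \mid 0 \leq x < p, \ 0 \leq y < d \}$.
 Let $u = (x,y) \in R$. Then $u + e_1$ lies in $R$ or $R + b_1$.
 If $y + 1 < d$, then $u + e_2$ and $u + e_2 - e_1$ lie in $R$ or $R - b_1$.
 If $y + 1 = d$, they lie in $R + b_2$ or $R + b_2 - b_1$, because $-p \leq x - 1 - q < x - q < p$.
 The negatives of these three vectors are handled by exchanging $u$ and $u'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_existence}]
 Take $\xi$ and the embeddings $\iota_a$ from Proposition \ref{prop_field}. The field $\xi$ is complete; denote its flow by $\phi$.
 Let $\pi \colon \Gamma \twoheadrightarrow F$ be the projection, and put $\tau(v_1,v_2) := v_1 + \sqrt{2}\,v_2$. Then
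 \begin{equation*}
  \beta(v) := \pi(v) \circ \phi_{\tau(v)}
 \end{equation*}
 is a smooth action of $\Gamma$ on $E_\epsilon$. The image under $\tau$ of any subgroup of finite index is dense in $\RR$.
 A point with finite orbit is fixed by a subgroup of finite index in $\ker \pi$, hence by the whole flow.
 So all finite orbits lie in the zero set of $\xi$.
 Moreover, $\beta$ agrees with an irrational rotation action outside a compact set.
 Using Lemma \ref{lem_twist}, we change $\beta$ for large $\abs{z}$ so that it agrees with $\rho$ outside a compact set.

 Choose $0 < r \leq \frac12$ such that $\iota_a^*\xi = J$ on $T_{\epsilon(a)}(2r)$ for all $a$.
 The proper subgroup $L_a := \pi^{-1}(H_a)$ preserves $\iota_a(T_{\epsilon(a)}(2r))$.
 It acts there through an irrational rotation action $\lambda_a$, since the relevant characters are products of $e^{i\tau}$ with characters of finite order.
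 Choose $\theta_a$ and $R_a$ for $L_a$ as in Lemma \ref{lem_hexagon}, and set
 \begin{equation*}
  I_\epsilon := \coprod_a \Gamma/L_a.
 \end{equation*}
 Let $j = u + L_a$ with $u \in R_a$, and let $v \in \Gamma$. Write $v + u = u' + \ell$ with $u' \in R_a$ and $\ell \in L_a$.
 We put $\epsilon(j) := \epsilon(a)$ and $c(v,j) := \theta_a(\ell)$. Then condition \ref{def_resolution}(\ref{r_cocycle}) holds.

 The maps $\kappa_j := \beta(u) \circ \iota_a \colon T_{\epsilon(a)}(2r) \to E_\epsilon$ have pairwise disjoint images and satisfy
 \begin{equation*}
  \beta(v) \circ \kappa_j = \kappa_{vj} \circ \lambda_a(\ell).
 \end{equation*}
 By Lemma \ref{lem_twist}, there is an action $\lambda_a'$ of $L_a$ which agrees with $\rho \circ \theta_a$ for $\abs{z} \leq r$
 and with $\lambda_a$ for $\abs{z} \geq \frac32 r$, and has no finite orbits outside the core.
 Redefine $\beta$ on the images of the $\kappa_j$ by putting $\lambda_a'$ in place of $\lambda_a$ in the last formula.
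 The result is a smooth action with the same finite orbits as before. The embeddings
 \begin{equation*}
  \sigma_j \colon T_{\epsilon(j)} \to E_\epsilon, \quad (y,z) \mapsto \kappa_j(y,rz) = \pi(u)\,\iota_a(y, re^{i\tau(u)}z)
 \end{equation*}
 now satisfy conditions \ref{def_resolution}(\ref{r_model}) and \ref{def_resolution}(\ref{r_orbits}) in place of the $s_j$.

 It remains to turn them into similarities. The self-map $(y,z) \mapsto (y,re^{i\tau(u)}z)$ of $T_{\epsilon(j)}$
 extends to a diffeomorphism of $\HH^n$ with support in $T_{\epsilon(j)}(2)$.
 So $\sigma_j$ extends to an embedding of $B$ with image $\pi(u)\iota_a(B)$, and these images are pairwise disjoint.
 Conjugating by $(y,z) \mapsto (y,\eta z)$ for small $\eta > 0$, we may assume that they lie in $\{ \abs{z} < \frac14 \}$
 and that $\beta = \rho$ for $\abs{z} \geq \frac14$.

 Inside an arbitrarily small neighbourhood of its image, an embedding of $B$ is isotopic to a similarity of any sufficiently small ratio:
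 Shrink it towards the image of the origin, linearise it, and deform the linear part to a multiple of an orthogonal map.
 This is the disc theorem for half-balls, cf.\ \cite[Ch.~8]{Hir76}.
 By isotopy extension, there is a diffeomorphism $h$ of $E_\epsilon$ with compact support in $\{ \abs{z} < \frac14 \}$
 such that the maps $s_j := h \circ \sigma_j$ are restrictions of similarities with a common ratio at most $\frac12$.
 Then $\beta_\epsilon := h \beta h^{-1}$ defines a resolution.
\end{proof}

\section{Smooth actions of abelian groups}\label{sec_smooth}

The singularities in Theorem \ref{thm_main} arise because the same two generators are responsible for all levels.
They can be avoided by using two new generators on each level.

\begin{theorem}\label{thm_smooth}
 For all sufficiently large even $n$, the group $\bigoplus_\NN \ZZ$ acts on $D^n$ by $C^\infty$-diffeomorphisms without finite orbits.
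\end{theorem}
\begin{proof}
 Choose smooth paths $\omega^r$ and $\nu^r$, $r \in [0,\infty)$, of characters of $\Gamma$ as follows.
 The character $\omega^r$ is trivial for $r \leq \frac12$, has infinite image for $r > \frac12$, and equals $\omega_0$ for $r \geq \frac34$.
 This is possible by the proof of Lemma \ref{lem_twist}.
 The character $\nu^r$ equals $\omega_0$ for $r \leq \frac12$ and is trivial for $r \geq \frac34$.
 Define actions of $\Gamma$ on $E_\pm$ by
 \begin{equation*}
  \lambda(v)(y,z) := (y,\omega^{\abs{z}}(v)z), \qquad \mu(v)(y,z) := (y,\nu^{\abs{z}}(v)z).
 \end{equation*}
 Fix resolutions of $T_+$ and $T_-$, and put
 \begin{equation*}
  \gamma^0_\epsilon(v) :=
  \begin{cases}
   \mu(v) & \text{for } \abs{z} \geq \frac14, \\
   s_{vj} \circ \lambda(c(v,j)) \circ s_j^{-1} & \text{on } s_j(T_{\epsilon(j)}), \\
   \beta_\epsilon(v) & \text{elsewhere.}
  \end{cases}
 \end{equation*}
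 Recursively, let $\gamma_\epsilon^{k+1}(v)$ be $s_j \circ \gamma^k_{\epsilon(j)}(v) \circ s_j^{-1}$ on $s_j(T_{\epsilon(j)})$ and the identity elsewhere.
 All of these are smooth actions of $\Gamma$ with support in $T_\epsilon(\frac34)$.

 Each $\gamma^k_\epsilon$ commutes with $\lambda$. Indeed, both preserve $T_\epsilon(\frac12)$, on which $\lambda$ is trivial,
 and on the complement $\gamma^k_\epsilon$ is either $\mu$ or trivial.
 The defining formulas then show that $\gamma^0_\epsilon$ commutes with $\gamma^{k+1}_\epsilon$.
 By induction, the actions $\gamma^k_\epsilon$, $k \geq 0$, commute pairwise.
 As in the proof of Theorem \ref{thm_main}, the actions $\lambda, \gamma^0_+, \gamma^1_+, \dots$ extend smoothly from $E_+$ to $D$.
 Together they define an action of $\bigoplus_\NN \Gamma$.

 Suppose that $x \in D$ has a finite orbit. Considering $\lambda$, we find that $x \in T_+(\frac12)$.
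 Now a point of $T_\epsilon(\frac12)$ with finite orbit under $\gamma^0_\epsilon$ lies in some $s_j(T_{\epsilon(j)})$ by \ref{def_resolution}(\ref{r_orbits}).
 It even lies in $s_j(T_{\epsilon(j)}(\frac12))$, since $\Gamma_j$ acts through $\lambda$.
 If it has a finite orbit under every $\gamma_\epsilon^k$, its preimage under $s_j$ has a finite orbit under every $\gamma_{\epsilon(j)}^k$.
 Repeating the argument, we obtain for each $k$ a tube $s_{j_1} \cdots s_{j_k}(T_{\epsilon(j_k)})$ of level $k$ which contains $x$.
 For $l < k$, the map $\gamma^l_+(v)$ sends this tube to the one in which $j_{l+1}$ is replaced by $vj_{l+1}$.
 So the orbit of $x$ has at least $2^k$ elements for every $k$, a contradiction.
\end{proof}

\section{Finite orbits of linear groups}\label{sec_linear}

Let $H$ be a subgroup of finite index in $G$, and let $H$ act on a closed ball $D$.
Then $G$ acts on the coinduced space $\operatorname{map}_H(G,D) \cong D^{[G:H]}$, which is again homeomorphic to a closed ball.
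Evaluation at $1$ is an $H$-equivariant map to $D$. So if $H$ has no finite orbit, neither has $G$.

\begin{corollary}
 Every finitely generated, virtually abelian group acts on a closed ball with virtually cyclic stabilisers.
\end{corollary}
\begin{proof}
 By coinduction, it suffices to consider $\ZZ^k$ with $k \geq 2$.
 Pull back the action of Theorem \ref{thm_main} along each coordinate projection $\ZZ^k \to \ZZ^2$, and take the product of these actions.
 A stabiliser has an image of rank at most one under all of these projections, so it has rank at most one.
\end{proof}

\begin{theorem}\label{thm_linear}
 Let $G$ be a finitely generated subgroup of $GL_d(\CC)$. Then every action of $G$ by homeomorphisms on a closed ball has a finite orbit
 if and only if $G$ is virtually cyclic.
\end{theorem}
\begin{proof}
 For virtually cyclic groups, apply Brouwer's theorem to a generator of a cyclic subgroup of finite index.
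 Suppose that $G$ is not virtually cyclic. We may pass to subgroups of finite index,
 so we assume that the Zariski closure $\mathbf{G}$ of $G$ is connected.
 Then all subgroups of finite index in $G$ are Zariski dense in $\mathbf{G}$.

 If $\mathbf{G}$ is nilpotent, then $G$ is a finitely generated nilpotent group which is not virtually cyclic.
 It surjects onto $\ZZ^2$, and Theorem \ref{thm_main} applies.

 Suppose that $\mathbf{G}$ is solvable, but not nilpotent. Then a maximal torus acts with a non-trivial weight on the abelianisation of the unipotent radical.
 This yields an algebraic epimorphism $\mathbf{G} \to \Aff(\CC)$.
 The image of $G$ has no finite orbit in $\CC$, and it contains an element whose linear part $\zeta_0$ is not a root of unity.
 In the spirit of Lima's example for the real affine group \cite{Lim64}, we compactify $\CC$ by a spiral.
 For $b \in \RR$, identify $\CC$ with the open unit disc via $z \mapsto z(1 + \abs{z}^2)^{(-1+ib)/2}$.
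 An affine map with linear part $\zeta$ then extends to the closed disc, and acts on the boundary circle by multiplication with $\zeta\abs{\zeta}^{-1+ib}$.
 Choosing $b$ such that $\zeta_0\abs{\zeta_0}^{-1+ib}$ has infinite order, we obtain an action without finite orbits.

 If $\mathbf{G}$ is not solvable, it surjects onto a simple adjoint group $\mathbf{S}$. Let $\Lambda$ be the image of $G$.
 The visual compactification of the symmetric space of $\mathbf{S}$ is a closed ball.
 The stabilisers of its points are compact or proper parabolic subgroups \cite[\S 2.17]{Ebe96}.
 So $\Lambda$ has no finite orbit there unless it is relatively compact.
 In the latter case, we may assume that the closure $K$ of $\Lambda$ is connected.
 It is a non-abelian compact Lie group, and therefore acts smoothly on a closed ball without fixed points \cite{Oli76}.
 A finite orbit of $\Lambda$ would be $K$-invariant, and hence would consist of fixed points.
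\end{proof}

\appendix
\section{On the zeros of invariant vector fields}\label{sec_fields}

We now prove Proposition \ref{prop_field}. The argument is the usual induction over orbit types,
cf.\ \cite{LR03}, adapted so that all zeros end up on cores.

A vector field $\xi$ with compact zero set on a $d$-manifold without boundary has a total index.
We use the following standard facts, see e.g.\ \cite[Ch.~5]{Hir76}.
The index is additive over closed and open subsets of the zero set, and multiplicative in finite coverings.
It is invariant under homotopies whose zeros stay in a compact set, and passing to $-\xi$ multiplies it by $(-1)^d$.
If $N$ is a closed manifold, the field $(0,iz)$ on $N \times \CC^k$ has index $\chi(N)$.
Finally, Hopf's theorem states that on a connected manifold of dimension at least two,
a field of index zero can be made nowhere zero by a change on a compact set.

List the subgroups of $F$ as $F = F_1, F_2, \dots, F_t = 1$, with non-increasing orders, and put $A_l := W^{F_1} \cup \dots \cup W^{F_l}$.
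We refer to the sets $g\iota_a(Y_{\epsilon(a)})$ as \emph{cores}. All vector fields on $W$ will be smooth, invariant,
tangent to $\partial W$ and equal to $J$ outside a compact set. Such fields exist, and they are tangent to all fixed point sets.

We construct by induction on $l$ a field $\xi$ and embeddings $\iota_a$ with properties (\ref{f_equivariant})--(\ref{f_model}) of Proposition \ref{prop_field}
such that the zeros of $\xi$ in $A_l$ are precisely the points of the cores, and all cores lie in $A_l$.
For $l = 0$, there is nothing to do, and the case $l = t$ is the proposition.

Suppose that this has been achieved for $l-1$, and write $H := F_l$.
Then $X := W^H \setminus A_{l-1}$ is the set of points with stabiliser exactly $H$.
All components of $W^H$ have even dimension. If a component of $W^H$ or of $\partial W^H$ meets $X$,
then the complement of $X$ in it is a finite union of closed submanifolds of codimension at least two.
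Hence its intersection with $X$ is connected and dense.
By property (\ref{f_model}), the zeros of $\xi$ in $X$ do not accumulate at $A_{l-1}$, so they form a compact set.

The group $F/H$ acts freely on $X$. The quotient $\overline{X}$ is a manifold with finitely many components, and $\xi$ descends to it.
Consider a compactly supported change of this field on $\overline{X}$, or on $\partial\overline{X}$, which is tangent to the boundary.
By partitions of unity and averaging, it extends to an invariant change of $\xi$ with compact support in $W \setminus A_{l-1}$.
If the given change avoids the cores, so does a suitable extension. We may therefore work on $\overline{X}$.

We will add new cores in $X$, but only in components of dimension at least six. The following holds both before and after this is done.

\begin{claim}\label{claim_boundary}
 The field $\xi$ can be changed on a compact set disjoint from $A_{l-1}$ and the cores so that all its zeros in $\partial X$ lie on cores.
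\end{claim}
\begin{proof}
 Let $P$ be a component of $\partial W^H$ which meets $X$. Its dimension is odd and at least three.
 Outside a compact subset of $P$, we have $\xi = J$, and the fields $(0,e^{is}iz)$, $s \in [0,\pi]$, connect $\xi$ to $-\xi$ there.
 So $\xi|_P$ has the same index as $-\xi|_P$, and this index is zero.

 A core which meets $P$ is contained in $W^H$. It intersects $P$ in a closed $3$-manifold, which contributes zero to the index.
 Hence $\xi$ has index zero on the complement of the cores in $P \cap X$.
 This complement is connected, since the new cores have codimension at least two.
 The index on its image in $\partial\overline{X}$ is then zero as well, and Hopf's theorem applies.
\end{proof}

Apply Claim \ref{claim_boundary} to make $\xi$ nowhere zero on $\partial X$.
Let $\overline{X}_0$ be a component of $\overline{X}$, and let $e$ be the index of $\xi$ on its interior.

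If $H = F$, then $\overline{X}_0 = W^F$ is compact. A nowhere vanishing field tangent to the boundary is homotopic to the outward normal
through nowhere vanishing fields. So $e = \chi(W^F) = 0$, and Hopf's theorem removes all zeros. No cores are needed in this case.

Now let $H \neq F$. Then $\overline{X}_0$ has dimension at least six and non-empty boundary.
The half-balls $g\iota_a(B)$ chosen so far meet each component of $\partial W^H$ in finitely many disjoint closed discs, so they do not cover it.
Hence we find $\abs{e}$ distinct points of $\partial\overline{X}_0$ with lifts in $\partial X$ outside these half-balls.
Each lift has an $H$-invariant neighbourhood of the form $\HH^6 \times \CC^{m-1}$, with $H$ acting diagonally on the last factor.
Choosing these neighbourhoods small, we obtain $\abs{e}$ new embeddings $\iota_a \colon B \to W \setminus A_{l-1}$ with $H_a = H$
such that properties (\ref{f_equivariant}) and (\ref{f_disjoint}) continue to hold. Let $\epsilon(a)$ be the sign of $e$.
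The new cores lie in $X$. Since $J$ is $H_a$-invariant, an invariant cut-off function allows us to change $\xi$ so that (\ref{f_model}) holds for them.
Do this for all components of $\overline{X}$, and apply Claim \ref{claim_boundary} once more.

Let $e'$ be the index of the resulting field on the complement of the cores in the interior of $\overline{X}_0$.
A field tangent to the boundary defines a continuous field on the double of $\overline{X}_0$.
All changes had compact support, so the index of the doubled field is still $2e$.
The double of a core $Y_{\epsilon(a)}$ contributes its Euler characteristic $2\chi(Y_{\epsilon(a)})$. Therefore,
\begin{equation*}
 2e = 2\sum_a \chi(Y_{\epsilon(a)}) + 2e' = 2e + 2e',
\end{equation*}
where the sum runs over the $\abs{e}$ new cores in $\overline{X}_0$. So $e' = 0$.
The complement of the cores in the interior of $\overline{X}_0$ is connected, and Hopf's theorem removes the remaining zeros.
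This completes the induction, and with it the proof of Proposition \ref{prop_field}.

\end{document}
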